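\documentclass[a4paper,reqno]{amsart}
\usepackage[totalwidth=14cm,totalheight=22cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\AdS}{\mathbb A\mathrm d\mathbb S}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dd}{\mathcal D}
\newcommand{\pr}[1]{\langle #1\rangle}

\begin{document}

\title[Constant Gauss curvature in $\AdS^{n+1}$]{Hypersurfaces of constant Gauss curvature in Anti-de Sitter space of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $n\geq2$ and $k>0$, every achronal sphere in the boundary of Anti-de Sitter $(n+1)$-space bounds a unique past-convex hypersurface of Gauss--Kronecker curvature $k$, in the viscosity sense. The regular parts of these hypersurfaces are real-analytic, and they foliate the future component of the complement of the convex hull in the domain of dependence. For $n=2$ this gives uniqueness of $K$-surfaces without any quasisymmetry assumption.

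The hypersurfaces are everywhere smooth if the sphere is differentiable and spacelike. In general they are not: for every $n\geq 3$ and $k>0$ we exhibit an acausal sphere with no smooth solution, and we find the optimal bound on the dimension of the flat faces in the domain of dependence. Singularities also occur in a $(3+1)$-dimensional spacetime with a closed Cauchy hypersurface.
\end{abstract}

\maketitle

\section{Introduction}

Surfaces of constant Gaussian curvature, or $K$-surfaces, are a basic tool in the three-dimensional Anti-de Sitter geometry initiated by Mess \cite{Mess}. Barbot, B\'eguin and Zeghib \cite{BBZ} showed that they foliate the complement of the convex core in a maximal globally hyperbolic spacetime with a closed Cauchy surface. Bonsante and Seppi \cite[Theorems 1.3 and 1.4]{BS} removed the group action. They constructed such a foliation for every weakly acausal curve in $\partial\AdS^3$, apart from two degenerate ones, and proved that the leaves are unique when the curve is the graph of a quasisymmetric homeomorphism. Their method uses the identification of $\AdS^3$ with $\mathrm{PSL}(2,\R)$ and is confined to dimension three.

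For the mean curvature the asymptotic Plateau problem is now solved in every dimension and for every admissible boundary, by Seppi, Smith and Toulisse \cite{SST} in the maximal case and by Trebeschi \cite{Tre} in general. For the scalar curvature, Bayard \cite{Bay} has solved a Dirichlet problem on bounded domains. The Gauss--Kronecker curvature has been studied in higher dimension in hyperbolic space \cite{RS} and in flat spacetimes \cite{BF}. The purpose of this paper is to treat it in $\AdS^{n+1}$, for all $n\geq2$ and all boundary data. We only discuss past-convex hypersurfaces, since reversing time gives the future-convex ones.

\subsection*{Existence and uniqueness}

An \emph{achronal sphere} $\Lambda\subset\partial\AdS^{n+1}=\mathbb S^{n-1}\times\R$ is the graph of a $1$-Lipschitz function $\lambda$. We write the curvature as $k=\tan^n\theta$ with $\theta\in(0,\pi/2)$, so that the equation for the shape operator $B$ is
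\begin{equation}\label{eq:main}
B>0,\qquad \det B=\tan^n\theta .
\end{equation}
Already for $n=2$, the boundary may force a solution to have lightlike parts. We therefore call \emph{$\theta$-hypersurface} an entire achronal graph which satisfies \eqref{eq:main} in the viscosity sense, with spacelike test hypersurfaces (Definition \ref{def:visc}). Every connected, properly embedded, spacelike $C^2$ solution of \eqref{eq:main} is a $\theta$-hypersurface.

\begin{theorem}\label{thm:unique}
Let $n\geq 2$ and $\theta\in(0,\pi/2)$. Every achronal sphere $\Lambda$ in $\partial\AdS^{n+1}$ is the boundary of exactly one $\theta$-hypersurface $S_\theta(\Lambda)$, and this hypersurface is past-convex. If $\lambda$ changes by at most $\epsilon$ in the uniform norm, so does the function whose graph is $S_\theta(\Lambda)$.
\end{theorem}

For $n=2$, Equation \eqref{eq:main} describes $K$-surfaces with $K=-1/\cos^2\theta$.

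\begin{cor}\label{cor:dim3}
A weakly acausal curve in $\partial\AdS^3$ bounds at most one past-convex achronal surface whose lightlike part is a union of lightlike triangles and whose spacelike part is a smooth $K$-surface, for each $K<-1$. In particular, the surfaces of \cite[Theorem 1.3]{BS} are unique.
\end{cor}

In dimension three, $K$-surfaces are parallel to surfaces of constant mean curvature, so Corollary \ref{cor:dim3} is closely related to the uniqueness theorem of \cite{Tre}. This relation is not available for $n\geq3$.

\subsection*{Regularity and foliations}

Let $\partial_+\Cc(\Lambda)$ and $\partial_+\Dd(\Lambda)$ be the future boundaries of the convex hull and of the domain of dependence of $\Lambda$, and let $\Dd_+(\Lambda)$ be the open region between them. Singularities can only occur on the boundary of this region.

\begin{theorem}\label{thm:reg}
Let $S=S_\theta(\Lambda)$.
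\begin{enumerate}
\item $S\cap\Dd_+(\Lambda)$ is a real-analytic spacelike solution of \eqref{eq:main}.
\item Every point of $S\cap\partial_+\Dd(\Lambda)$ lies on a light ray contained in $S$.
\item Every remaining point of $S$ lies in a face $F\subset S\cap \partial_+\Cc(\Lambda)$ which is the convex hull of a subset of $\Lambda$ in a spacelike plane, with $1\leq\dim F<n/2$. These points form a set of zero $(n-1)$-dimensional Hausdorff measure.
\item If $\lambda$ is differentiable and $|d\lambda|<1$ at every point, then all points of $S$ are in $\Dd_+(\Lambda)$. Hence $S$ is a properly embedded real-analytic spacelike hypersurface.
\end{enumerate}
\end{theorem}

As a result, the foliation theorem of \cite{BS} holds in every dimension.

\begin{theorem}\label{thm:fol}
If $\Dd_+(\Lambda)$ is not empty, then the real-analytic hypersurfaces $S_\theta(\Lambda)\cap\Dd_+(\Lambda)$ are all nonempty and foliate it. They are the level sets of a continuous function $\Theta:\Dd_+(\Lambda)\to(0,\pi/2)$. If $p'$ is in the future of $p$ at Lorentzian distance $\tau$, then
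\[
\Theta(p')\geq\Theta(p)+\tau .
\]
\end{theorem}

The inequality is sharp when $\Lambda$ bounds a spacelike plane. By uniqueness, the foliation is invariant under the time-preserving isometries which preserve $\Lambda$. A maximal globally hyperbolic Anti-de Sitter spacetime with a closed Cauchy hypersurface is a quotient of a domain $\Dd(\Lambda)$ \cite{Mess,ABBZ}. Thus, in any dimension, the complement of its convex core is foliated by hypersurfaces of constant Gauss--Kronecker curvature.

\subsection*{Singular hypersurfaces}

One would like $S_\theta(\Lambda)$ to be smooth whenever $\Lambda$ is acausal, as it is for $n=2$. This fails in every higher dimension and for every value of the curvature.

\begin{theorem}\label{thm:sing}
Let $n\geq3$, $\theta\in(0,\pi/2)$ and $1\leq j<n/2$. There is a function $\lambda$ with Lipschitz constant less than $1$ such that $S_\theta(\Lambda)$ has a face as in Theorem \ref{thm:reg}(3) which is a totally geodesic copy of $\Hyp^j$. In particular, $\Lambda$ bounds no properly embedded spacelike $C^2$ solution of \eqref{eq:main}.
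\end{theorem}

So the bound in Theorem \ref{thm:reg}(3) is optimal, and differentiability cannot be dropped from Theorem \ref{thm:reg}(4). A cocompact group action does not prevent singularities either.

\begin{theorem}\label{thm:compact}
There is a maximal globally hyperbolic Anti-de Sitter spacetime of dimension $3+1$, with a closed Cauchy hypersurface, in which no spacelike $C^2$ Cauchy hypersurface satisfies \eqref{eq:main} when $\theta$ is sufficiently small.
\end{theorem}

The closest earlier results are those of Bonsante and Fillastre \cite{BF} on flat spacetimes with a closed Cauchy hypersurface. They obtained weak solutions, met the same threshold $n/2$, and adapted Pogorelov's example \cite{Pog} to produce singular solutions. In the flat case the support function solves a Monge--Amp\`ere equation with no gradient term. In Anti-de Sitter space the equation depends on the gradient and degenerates at lightlike planes, and so does its dual.

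We do not construct compact singular examples for $n\geq4$, and we do not study the differentiability of $\Theta$.

\subsection*{Organization of the paper}

Section \ref{sec:prel} describes past-convex hypersurfaces as infima of planes and defines $\theta$-hypersurfaces. Section \ref{sec:comp} proves a comparison principle. The idea of using isometries to make the Lorentzian distance between two hypersurfaces attain its maximum is taken from \cite{Tre}; we combine it with the doubling of variables of \cite{CIL}. Section \ref{sec:exist} proves Theorem \ref{thm:unique} by Perron's method. Section \ref{sec:reg} proves Theorem \ref{thm:reg} by adapting Caffarelli's localization argument, and Section \ref{sec:fol} proves Theorem \ref{thm:fol}. Section \ref{sec:barrier} constructs a barrier of Pogorelov type and deduces Theorems \ref{thm:sing} and \ref{thm:compact}.

\section{Convex hypersurfaces in Anti-de Sitter space}\label{sec:prel}

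\subsection{The conformal model}

We refer to \cite{survey,Tre} for the background recalled here. The space $\AdS^{n+1}$ is the universal cover of the quadric $\pr{x,x}=-1$ in $\R^{n,2}$. Let $\D$ be the open unit ball of $\R^n$, and put $z_0=\sqrt{1-|z|^2}$ for $z\in\overline\D$. We identify $\AdS^{n+1}$ with $\D\times\R$ through the covering map
\[
(z,t)\longmapsto x=z_0^{-1}(z,\cos t,\sin t).
\]
The metric is $z_0^{-2}(g_{\mathbb S}-dt^2)$, where $g_{\mathbb S}$ is the round metric of the hemisphere $\{(z,z_0)\}$. We denote the round distance by $\delta$. The boundary at infinity is $\partial\D\times\R$. All isometries below preserve the time orientation, and they extend to the boundary. The time translations $t\mapsto t+s$ are isometries. ``Above'' means ``for larger $t$'', in the weak sense.

An \emph{achronal hypersurface} is the graph $S$ of a function $f:\overline\D\to\R$ which is $1$-Lipschitz for $\delta$. Its boundary is the achronal sphere given by $\lambda=f|_{\partial\D}$. Points of $S$ are understood to lie over $\D$ unless otherwise stated. A connected, properly embedded spacelike hypersurface is an achronal hypersurface.

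A \emph{plane} is the graph of one of the $1$-Lipschitz functions
\[
h_{a,s}(z)=s+\arccos(a\cdot z),\qquad a\in\overline\D,\quad s\in\R.
\]
Planes are totally geodesic. They are spacelike if $|a|<1$. If $|a|=1$ they are lightlike, and $h_{a,s}=s+\delta(\cdot,a)$. For $s\in[-\pi,0]$, the sign of $h_{a,s}(z)$ is that of $\cos s-a\cdot z$, and for other $s$ it is constant. Hence, for every plane $h$,
\begin{equation}\label{eq:convex}
\{h\geq0\}\text{ is convex},\qquad h(z)\geq0,\ h(w)>0\ \Longrightarrow\ h>0\text{ on }(z,w].
\end{equation}

An achronal hypersurface is \emph{past-convex} if $f$ is an infimum of planes. A \emph{support plane} is a plane $h\geq f$ which agrees with $f$ at some point. By compactness, a past-convex hypersurface has a support plane at each point. Given $\Lambda$, set
\[
f_0=\inf\{h:\ h\text{ is a plane},\ h\geq\lambda\text{ on }\partial\D\},\qquad
f_{\pi/2}=\min_{\xi\in\partial\D}\big(\lambda(\xi)+\delta(\cdot,\xi)\big).
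\]
Both functions are past-convex and extend $\lambda$, and every past-convex extension lies between them. Their graphs are $\partial_+\Cc(\Lambda)$ and $\partial_+\Dd(\Lambda)$, and $\Dd_+(\Lambda)=\{f_0<t<f_{\pi/2}\}$. We take this as the definition in the degenerate case where $\Lambda$ bounds a lightlike plane.

Near the point $o=(0,0)$ we use the affine chart
\[
y=z/\cos t,\qquad u=-\tan t,
\]
in which planes are affine and $u$ increases towards the past.

\begin{lemma}\label{lem:basic}
Let $S$ be past-convex with boundary $\Lambda$, and let $p\in S$.
\begin{enumerate}
\item If $p=o$, then near $o$ the hypersurface $S$ is the graph of a convex function $u(y)$. The supporting affine functions of $u$ correspond exactly to the support planes of $S$.
\item $S$ has a lightlike support plane at $p$ if and only if $p\in\partial_+\Dd(\Lambda)$. Such a plane meets $S$ along a light ray from $p$ to $\Lambda$.
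\item If $\{t=0\}$ is a support plane at $p$, then the face $F=\{f=0\}\subset\overline\D$ is convex. If $p$ is in the convex hull of $F\cap\partial\D$, then $p\in\partial_+\Cc(\Lambda)$. If $F=\{p\}$, then $p\notin\partial_+\Cc(\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Only planes passing close to $o$ matter near $o$. So $u$ is the maximum of a compact family of affine functions, and its subdifferential at $0$ is the convex hull of the slopes of the support planes at $o$. The planes through $o$ are $t=-\arcsin(b\cdot z)$, that is $u=b\cdot y$, with $|b|\leq1$. Since $|f|\leq\pi/2$, such a plane supports $S$ if and only if $\sin f(z)+b\cdot z\leq0$ for all $z$. This condition is convex in $b$, which proves the claim at $o$. Any other point can be moved to $o$ by an isometry, which is projective in the chart.

(2) If $s+\delta(\cdot,a)$ supports $S$ over $z$, then $s\geq\lambda(a)$ and
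\[
f(z)\geq\lambda(a)+\delta(z,a)\geq f_{\pi/2}(z)\geq f(z).
\]
So equalities hold, and the Lipschitz condition forces $f=s+\delta(\cdot,a)$ on the spherical arc from $a$ to $z$. The converse follows from the definition of $f_{\pi/2}$.

(3) By \eqref{eq:convex}, the sets $F=\{f\geq 0\}$ and $\{f_0\geq0\}$ are convex, which gives the first two claims. If $F=\{p\}$, then $\{t=-\epsilon\}$ is above $\Lambda$ for small $\epsilon>0$, so $f_0<0$.
\end{proof}

\subsection{Viscosity solutions}

For a spacelike $C^2$ hypersurface $\Sigma$ with future unit normal $N$, we set $B=-\nabla N$, so that past-convex hypersurfaces have $B\geq0$. For instance, the graph of $\arcsin(z_0\sin\theta)$ is umbilical with $B=\tan\theta\,\mathrm{Id}$. We say that $\Sigma$ \emph{touches $S$ from the past} (resp.\ \emph{from the future}) at $p\in\Sigma\cap S$ if it lies below (resp.\ above) $S$ near $p$.

\begin{defi}\label{def:visc}
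Let $S$ be an achronal hypersurface. In the conditions below, $\Sigma$ ranges over spacelike $C^2$ hypersurfaces, not necessarily entire, and $\kappa_1,\dots,\kappa_n$ are its principal curvatures at the contact point.
\begin{itemize}
\item For $\theta\in[0,\pi/2)$, $S$ is a \emph{$\theta$-supersolution} if all $\kappa_i\geq0$ and $\prod\kappa_i\geq\tan^n\theta$ whenever $\Sigma$ touches $S$ from the past.
\item For $\theta\in(0,\pi/2]$, $S$ is a \emph{$\theta$-subsolution} if $\prod\max(\kappa_i,0)\leq\tan^n\theta$ whenever $\Sigma$ touches $S$ from the future.
\item For $\theta\in(0,\pi/2)$, $S$ is a \emph{$\theta$-hypersurface} if it is both.
\end{itemize}
\end{defi}

Every achronal hypersurface is a $\pi/2$-subsolution, and every past-convex one is a $0$-supersolution. No spacelike $\Sigma$ touches $S$ from the past at a point with a lightlike support plane. In particular, $\partial_+\Dd(\Lambda)$ is a $\theta$-supersolution for every $\theta$.

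In the affine chart, the graph of a $C^2$ function $u$ is parameterized by $q^{-1/2}(y,1,-u)$ and has normal vector $(Du,\,y\cdot Du-u,\,-1)$, of squared norm $-g$, where
\[
q=1+u^2-|y|^2,\qquad g=1-|Du|^2+(y\cdot Du-u)^2 .
\]
It is spacelike where $g>0$. The first fundamental form has determinant $g\,q^{-n-1}$ and the second fundamental form is $(qg)^{-1/2}D^2u$. As in \cite{BS} for $n=2$, it follows that
\begin{equation}\label{eq:MA}
\det B=(q/g)^{(n+2)/2}\det D^2u .
\end{equation}

\section{A comparison principle}\label{sec:comp}

For $\tau\in[0,\pi]$ and $z,w\in\overline\D$, let
\[
d_\tau(z,w)=\arccos(z\cdot w+z_0w_0\cos\tau).
\]
The points $x=(w,t)$ and $x'=(z,t')$ satisfy $-\pr{x,x'}=(\cos(t'-t)-z\cdot w)/(z_0w_0)$. Hence $(z,t+d_\tau(z,w))$ lies at Lorentzian distance $\tau$ in the future of $(w,t)$. For $0<\tau<\pi$, the function $d_\tau$ is smooth on $\D\times\D$. Moreover $d_\tau(z,z)\leq\tau$, and $d_\tau(z,w)=\delta(z,w)$ as soon as $z$ or $w$ is in $\partial\D$.

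\begin{theorem}\label{thm:comp}
Let $f$ be a $\theta$-supersolution and $\hat f$ a $\hat\theta$-subsolution, with $\hat f\leq f$ on $\partial\D$. Put $\tau_0=\max(\hat\theta-\theta,0)$. Then
\[
\hat f(z)\leq f(w)+d_{\tau_0}(z,w)\qquad\text{for all }z,w\in\overline\D .
\]
In particular $\hat f\leq f+\tau_0$.
\end{theorem}

\begin{proof}
It suffices to prove the inequality with $\tau_0$ replaced by any $\tau\in(\tau_0,\pi)$. Suppose that the maximum $M$ of $\hat f(z)-f(w)-d_\tau(z,w)$ on $\overline\D\times\overline\D$ is positive, and let it be attained at $(z,w)$.

\emph{Step 1: The maximum is interior.} If $z\in\partial\D$, then $\hat f(z)\leq f(z)\leq f(w)+\delta(z,w)$. If $w\in\partial\D$, then $\hat f(z)\leq\hat f(w)+\delta(z,w)\leq f(w)+\delta(z,w)$. In both cases $M\leq0$. Hence $z,w\in\D$. We replace $\hat f$ by $\hat f-M$, which is still a subsolution. Now $\hat p=(z,\hat f(z))$ is at distance $\tau$ in the future of $p=(w,f(w))$.

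\emph{Step 2: Test hypersurfaces.} Let $H$ be the Hessian of $d_\tau$ at $(z,w)$. By the theorem on sums \cite[Theorem 3.2]{CIL}, for every $\epsilon>0$ there are symmetric matrices $X,Y$ such that
\[
\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\leq H+\epsilon H^2,
\]
where $(D_zd_\tau,X)$ is a limit of jets of functions touching $\hat f$ from above at points tending to $z$, and $(-D_wd_\tau,Y)$ is a limit of jets of functions touching $f$ from below at points tending to $w$.

Let $\hat\Sigma\ni\hat p$ and $\Sigma\ni p$ be the graphs of the quadratic polynomials with these two jets. They are tangent to the level sets of the distance from $p$ and from $\hat p$ respectively. So they are spacelike and orthogonal to the geodesic $p\hat p$. The conditions of Definition \ref{def:visc} are closed. Therefore the principal curvatures $\tan\alpha_i$ of $\Sigma$ at $p$ and $\tan\hat\alpha_i$ of $\hat\Sigma$ at $\hat p$, listed in increasing order with angles in $(-\pi/2,\pi/2)$, satisfy
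\begin{equation}\label{eq:jets}
\alpha_i\geq0,\qquad\prod\tan\alpha_i\geq\tan^n\theta,\qquad\prod\max(\tan\hat\alpha_i,0)\leq\tan^n\hat\theta .
\end{equation}

\emph{Step 3: $\hat\alpha_i\geq\alpha_i+\tau-O(\epsilon)$.} Replace $X$ by $X-C\epsilon\,\mathrm{Id}$ and $Y$ by $Y+C\epsilon\,\mathrm{Id}$, with $C=\|H\|^2+1$. The first-order jets do not depend on $\epsilon$, so the shape operators, and hence the angles, change by $O(\epsilon)$. Denote the new shape operators by $B$ and $\hat B$. The matrix inequality now holds strictly with $H$ on the right. Thus $-\pr{x,\hat x}\geq\cos\tau$ for all points $x,\hat x$ of the new hypersurfaces close to $p,\hat p$.

In $\R^{n,2}$ we have $\hat p=\cos\tau\,p+\sin\tau\,N$ and $\hat N=-\sin\tau\,p+\cos\tau\,N$. Both tangent spaces equal $\{p,N\}^\perp$. Up to terms of order three,
\[
x=p+v+\tfrac12\big(|v|^2p-\pr{Bv,v}N\big),\qquad
\hat x=\hat p+\hat v+\tfrac12\big(|\hat v|^2\hat p-\pr{\hat B\hat v,\hat v}\hat N\big).
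\]
Expanding $-\pr{x,\hat x}$, we get
\[
\pr{(\cos\tau-\sin\tau\,B)v,v}+\pr{(\cos\tau+\sin\tau\,\hat B)\hat v,\hat v}-2\pr{v,\hat v}\geq0
\]
for all $v,\hat v$. Hence $\cos\tau-\sin\tau\,B>0$, and $\cos\tau+\sin\tau\,\hat B\geq(\cos\tau-\sin\tau\,B)^{-1}$. For an eigenvalue $\tan\alpha$ of $B$, the first inequality means that $\alpha+\tau<\pi/2$, and
\[
(\cos\tau-\sin\tau\tan\alpha)^{-1}=\cos\tau+\sin\tau\tan(\alpha+\tau).
\]
The claim follows from the monotonicity of eigenvalues.

\emph{Step 4: Conclusion.} Fix $\tau'\in(\tau_0,\tau)$. For small $\epsilon$ we have $\alpha_i+\tau'\leq\hat\alpha_i<\pi/2$. Since $\alpha_n\geq\theta$, also $\theta+\tau'<\pi/2$. The function which sends $s=\log\tan\alpha$ to
\[
\log\tan(\alpha+\tau')=\log(e^s+\tan\tau')-\log(1-e^s\tan\tau')
\]
is increasing and convex. By Jensen's inequality and \eqref{eq:jets},
\[
\prod\tan\hat\alpha_i\geq\prod\tan(\alpha_i+\tau')\geq\tan^n(\theta+\tau')
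\]
(this is obvious if $\theta=0$). As $\theta+\tau'>\hat\theta$, this contradicts \eqref{eq:jets}.
\end{proof}

\section{Existence and uniqueness of constant-curvature hypersurfaces}\label{sec:exist}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Uniqueness and the dependence on $\lambda$ follow from Theorem \ref{thm:comp} with $\hat\theta=\theta$, after a time translation. For existence, let $\mathcal F$ be the family of past-convex $\theta$-supersolutions which extend $\lambda$. It contains $f_{\pi/2}$. The function $f=\inf\mathcal F$ is past-convex and extends $\lambda$. Let $S$ be its graph.

\emph{Step 1: $S$ is a supersolution.} Let the spacelike graph of $\psi$ touch $S$ from the past over $z$. After subtracting $|\cdot-z|^4$ from $\psi$, we may assume that the contact is strict. Choose $f_i\in\mathcal F$ with $f_i(z)\to f(z)$. Then $f_i-\psi$ has a local minimum at a point $z_i\to z$. So a time translate of the graph of $\psi$ touches $f_i$ from the past over $z_i$. The required inequalities hold at $z_i$, and therefore at $z$.

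\emph{Step 2: $S$ is a subsolution.} Otherwise some $\Sigma$ touches $S$ from the future with $B>0$ and $\det B>\tan^n\theta$. We may assume that the contact point is $o$ and that the tangent plane is $P=\{t=0\}$. In the affine chart there are $R>0$ and a positive definite quadratic form $Q$ such that $\det D^2Q>\tan^n\theta$ and $u>Q$ for $0<|y|\leq R$. By Lemma \ref{lem:basic}, $P$ is a support plane whose face is convex and has $o$ as an isolated point. Hence $f<0$ on $\overline\D\setminus\{0\}$.

If $r\in(0,R)$ and $\epsilon>0$ are small, the graph of $Q+\epsilon$ over $\{|y|\leq r\}$ is spacelike and has $\det B>\tan^n\theta$, by \eqref{eq:MA}. Its tangent planes are uniformly close to $P$. So they are strictly above $S$, boundary included, except over the part of $S$ where $|y|<R$. Fix such an $r$, and decrease $\epsilon$ until $Q+\epsilon<u$ for $r\leq|y|\leq R$.

Let $\tilde f$ be the infimum of $f$ and of these tangent planes. It is past-convex. Its graph coincides with $S$ outside a compact subset of $\{|y|<r\}$, and over $\{|y|<r\}$ it is the graph of $\max(u,Q+\epsilon)$. A hypersurface touching it from the past touches either $S$ or the graph of $Q+\epsilon$ from the past. Thus $\tilde f\in\mathcal F$. But $\tilde f(0)<f(0)$, a contradiction.
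\end{proof}

From now on, $f_\theta$ denotes the function whose graph is $S_\theta(\Lambda)$.

\begin{proof}[Proof of Corollary \ref{cor:dim3}]
Lift the surface to the universal cover. It suffices to check Definition \ref{def:visc}, which clearly holds on the spacelike part. A point of a lightlike triangle has a lightlike support plane, so no spacelike $\Sigma$ touches there from the past. It is also interior to a segment in the triangle, so no $\Sigma$ with $B>0$ touches there from the future.
\end{proof}

\section{Regularity}\label{sec:reg}

Let $S=S_\theta(\Lambda)$. Near any of its points, moved to $o$, we write $S$ as the graph of a convex function $u$.

\begin{lemma}\label{lem:bounds}
There is a constant $C_0$ such that $\det D^2u\leq C_0$ near $0$, in the viscosity sense. Near any point which is not on $\partial_+\Dd(\Lambda)$, the function $u$ is a viscosity solution of
\begin{equation}\label{eq:MA2}
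\det D^2u=\tan^n\theta\,(g/q)^{(n+2)/2},
\end{equation}
and $\det D^2u\geq c_0$ in the viscosity sense, for some $c_0>0$.
\end{lemma}

\begin{proof}
Suppose that $\varphi\leq u$ touches $u$, with $D^2\varphi>0$. Its tangent plane is a support plane which has no segment in common with $S$ at the contact point. By Lemma \ref{lem:basic}(2) this plane is spacelike. So the graph of $\varphi$ is a test hypersurface, and the first claim follows from \eqref{eq:MA}, because $g/q$ is bounded. Over a compact set disjoint from $\partial_+\Dd(\Lambda)$, the support planes form a compact set of spacelike planes. Thus $g$ has a positive lower bound on them, and the other claims also follow from \eqref{eq:MA}.
\end{proof}

We shall use the following known results on convex functions.
\begin{itemize}
\item[(A)] A strictly convex viscosity solution of $\det D^2u=G(y,u,Du)$ is real-analytic, if $G$ is positive and real-analytic near all the points $(y,u(y),b)$ with $b\in\partial u(y)$. Indeed, $u$ is $C^1$ by \cite{Caf1}, hence an Alexandrov solution \cite[Section 1.7]{Gut}. It is then $C^{1,\alpha}$ by \cite{Caf3} and $C^{2,\alpha}$ by \cite{Caf2}, and one concludes by Schauder theory and \cite{Mor}.
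\item[(B)] Suppose that $\det D^2u\geq c_0>0$ in the Alexandrov sense. Then every set on which $u$ agrees with a supporting affine function has dimension less than $n/2$ \cite{Caf5}. The set of points where $u$ is not strictly convex has zero $(n-1)$-dimensional Hausdorff measure \cite[Theorem 1.1]{Moo}.
\end{itemize}
The viscosity inequality $\det D^2u\geq c_0$ implies the hypothesis of (B), since a convex function is twice differentiable almost everywhere.

Caffarelli's localization theorem \cite{Caf1} excludes extreme points of a face only where both bounds on $\det D^2u$ hold. Here a face might have an extreme point on $\partial_+\Dd(\Lambda)$, where the lower bound is lost. As in \cite{Caf4}, it is enough to have the lower bound near another point of the face.

\begin{prop}\label{prop:face}
Let $\{t=0\}$ be a support plane of $S$, with face $F$. Suppose that $F$ is not a single point and contains a point $p\in\D$ which is not on $\partial_+\Dd(\Lambda)$. Then $F$ is the convex hull of $F\cap\partial\D$.
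\end{prop}

\begin{proof}
Otherwise $F$ has an extreme point in $\D$. Exposed points are dense among extreme points, so $F$ has an exposed point in $\D$. We move it to $o$ by an isometry preserving $\{t=0\}$. On a small closed ball $U$ around $0$ we have $u\geq0$, $\{u=0\}=F\cap U$ and $\det D^2u\leq C_0$. There is a linear function $\ell$ which is positive on $F\setminus\{0\}$.

The set $F\setminus\{0\}$ contains points arbitrarily close to $0$ which are not on $\partial_+\Dd(\Lambda)$. This is clear if $p=0$. If $p\neq0$, then $f_{\pi/2}>0$ on $(0,p]$ by \eqref{eq:convex}. Choose such a point $y_1$ and normalize $\ell(y_1)=1$. If $y_1$ is close enough to $0$, then $F\cap\{\ell\leq2\}$ is in the interior of $U$. Set
\[
v=u-\epsilon(2-\ell),\qquad Z=\{y\in U:v(y)<0\},\qquad\eta=-\inf_Z\ell .
\]
The convex set $Z$ contains $0$ and $y_1$. As $\epsilon\to0$, it lies in arbitrarily small neighborhoods of $F\cap\{\ell\leq2\}$. Hence $\eta\to0$, and for small $\epsilon$ we have $v=0$ on $\partial Z$ and $-3\epsilon\leq v\leq0$ on $Z$. The constants below do not depend on $\epsilon$.

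\emph{Step 1: $|Z|^2\leq C\epsilon^n$.} Fix a ratio $\mu\in(0,1)$ so small that $\det D^2u\geq c_0$ on $y_1+\mu(U-y_1)$. By John's lemma, the subset $y_1+\mu(Z-y_1)$ of $Z$ contains an ellipsoid $E$ with $|E|\geq|Z|/C$. Write $E=\{Q<1\}$, where $Q$ is a quadratic form centered at the center of $E$. The function $v-4\epsilon Q$ is at least $-3\epsilon$ at the center and at most $-4\epsilon$ on $\partial E$. So it has an interior maximum, and $c_0\leq\det D^2(4\epsilon Q)=C\epsilon^n|E|^{-2}$.

\emph{Step 2: $\epsilon^n\leq C\eta|Z|^2$.} Put $s=(\ell+\eta)/(2+\eta)$. The range of $s$ on $Z$ is contained in $(0,1)$ and has length at least $1/3$. By John's lemma we can complete $s$ to affine coordinates $(\xi,s)\in\R^{n-1}\times\R$ such that $|\xi|<1$ on $Z$ and $dy=J\,d\xi\,ds$ with $J\leq C|Z|$. Let
\[
\psi=Ms^{1/n}(|\xi|^2-4),\qquad M^n=2nC_0J^2 .
\]
On $Z$, its Hessian in $(\xi,s)$ is positive definite, with determinant at least
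\[
2^{n-1}M^n\,\tfrac1n\big(3-\tfrac5n\big)s^{-1}\geq M^n/n .
\]
Thus $\det D^2_y\psi>C_0$, and $v-\psi$ has no interior minimum. Since $v-\psi\geq0$ on $\partial Z$, we obtain $-2\epsilon=v(0)\geq\psi(0)\geq-4M\eta^{1/n}$, as claimed.

The two steps give $1\leq C\eta$, which is false for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Item (2) is Lemma \ref{lem:basic}(2). Let $p\in S\setminus\partial_+\Dd(\Lambda)$, and let $F$ be the face of any support plane at $p$. This plane is spacelike. By Proposition \ref{prop:face} and Lemma \ref{lem:basic}(3), either $F=\{p\}$ and $p\in\Dd_+(\Lambda)$, or $F$ is the convex hull of its points at infinity and $F\subset\partial_+\Cc(\Lambda)$. Hence $u$ is strictly convex on $S\cap\Dd_+(\Lambda)$, and (1) follows from Lemma \ref{lem:bounds} and (A). Item (3) follows from Lemma \ref{lem:bounds} and (B).

For (4), suppose that $S$ has a point $x\notin\Dd_+(\Lambda)$. By (2) and (3), $S$ contains a lightlike or spacelike ray from $x$ to a point of $\Lambda$. By hypothesis, the boundary of some spacelike plane is tangent to $\Lambda$ at this point. We may assume that the plane is $\{t=0\}$ and that the point is represented by $\xi_+=(e_1,1,0)\in\R^{n,2}$. Let $\xi_-=(-e_1,1,0)$. Let $\gamma_r$ be the isometry which preserves $\{t=0\}$, multiplies $\xi_\pm$ by $e^{\mp r}$, and is the identity on $\{\xi_+,\xi_-\}^\perp$.

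In the Minkowski chart $\{\pr{\cdot,\xi_-}<0\}$ of the boundary, $\gamma_r$ is the dilation of factor $e^r$ centered at $\xi_+$. By tangency, every limit of the $1$-Lipschitz functions defining $\gamma_r\Lambda$, as $r\to+\infty$, vanishes on $\partial\D\setminus\{-e_1\}$. So these functions converge uniformly to $0$. By Theorem \ref{thm:unique}, $\gamma_rS$ converges to the umbilical graph of $\arcsin(z_0\sin\theta)$.

Now write $x=a\xi_++b\xi_-+v$ with $v\perp\xi_\pm$ and $b\geq0$. If $b=0$, the images of the ray converge to the light ray $v+\R_+\xi_+$. If $b>0$, they converge to the geodesic joining $\xi_-$ to $\xi_+$. In both cases the umbilical hypersurface contains a geodesic segment, which is impossible.
\end{proof}

\section{Foliations of the complement of the convex hull}\label{sec:fol}

\begin{proof}[Proof of Theorem \ref{thm:fol}]
\emph{Step 1: Each point of $\Dd_+(\Lambda)$ lies on exactly one leaf.} Recall that $f_0\leq f_\theta\leq f_{\pi/2}$, that $f_0$ is a $0$-supersolution, and that $f_{\pi/2}$ is a $\pi/2$-subsolution. Theorem \ref{thm:comp} gives
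\[
f_\theta\leq f_{\theta'}\leq f_\theta+\theta'-\theta\qquad\text{for }0\leq\theta\leq\theta'\leq\pi/2 .
\]
So $f_\theta(z)$ moves continuously from $f_0(z)$ to $f_{\pi/2}(z)$, and each $p\in\Dd_+(\Lambda)$ lies on some $S_\theta(\Lambda)$ with $0<\theta<\pi/2$. If $p$ were also on $S_{\theta'}(\Lambda)$ with $\theta'>\theta$, then $S_\theta(\Lambda)$, which is smooth near $p$, would touch it from the past. This would give $\tan^n\theta\geq\tan^n\theta'$.

Thus $\Theta$ is well defined. It is continuous because the sets $\{\Theta<\theta\}=\{t<f_\theta\}$ and $\{\Theta>\theta\}=\{t>f_\theta\}$ are open in $\Dd_+(\Lambda)$. The map $(z,t)\mapsto(z,\Theta(z,t))$ is a homeomorphism onto an open set, and is a foliation chart. The inequality $\Theta(p')\geq\Theta(p)+\tau$ follows from Theorem \ref{thm:comp}, since $d_\tau$ is strictly increasing in $\tau$ on $\D\times\D$.

\emph{Step 2: No leaf is empty.} The set $\partial_+\Cc(\Lambda)\setminus\partial_+\Dd(\Lambda)$ is nonempty and open in $\partial_+\Cc(\Lambda)$. By Theorem \ref{thm:reg}(3), it follows that $f_\theta\neq f_0$. So some plane is above $\Lambda$ but not above $S_\theta(\Lambda)$. It cannot be lightlike, and we move it to $\{t=0\}$. For small $\epsilon>0$, the function $f_\theta-\arcsin(\epsilon z_0)$ has a positive maximum, attained in $\D$. Hence a hypersurface with $B>0$ touches $S_\theta(\Lambda)$ from the future at some point $p$. The face of its tangent plane is $\{p\}$, so $p\notin\partial_+\Cc(\Lambda)$.

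Suppose that $p\in\partial_+\Dd(\Lambda)$. In a suitable chart centered at $p$ we then have $u\geq c|y|^2$ and $u\geq b\cdot y$, with $c>0$ and $|b|=1$. For any $M>0$, near $0$,
\[
u\geq(1-s)\,c|y|^2+s\,b\cdot y,\qquad s=\tfrac12+M\,b\cdot y .
\]
The right-hand side vanishes at $0$ and has Hessian $c\,\mathrm{Id}+2M\,b\otimes b$ there. For large $M$ this contradicts Lemma \ref{lem:bounds}. Therefore $p\in\Dd_+(\Lambda)$.
\end{proof}

\section{The construction of singular solutions}\label{sec:barrier}

\subsection{A barrier of Pogorelov type}

Fix $1\leq j<n/2$. Put $m=n-j$ and $\alpha=2m/n\in(1,2)$, and write $z=(z',z'')\in\R^j\times\R^m$.

\begin{prop}\label{prop:barrier}
There is a constant $\kappa=\kappa(n,j)>0$ with the following property. Let $c\in(0,1)$, and suppose that $\lambda\leq-\arcsin(c|z''|)$ on $\partial\D$, with equality where $z''=0$. Suppose that some $\rho_1\in(0,1/2]$ satisfies
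\begin{equation}\label{eq:cond}
\tan\theta\leq\kappa\,c\,\rho_1^{1-\alpha},\qquad \sqrt{1-c^2}\,\tan\theta\leq\tfrac{\alpha-1}{\alpha}\,c\,\rho_1 .
\end{equation}
Then $f_\theta\leq0$, with equality exactly where $z''=0$.
\end{prop}

\begin{proof}
Write $x=(Y,W,T)\in\R^{j,1}\times\R^m\times\R$, so that $z_0Y=(z',\cos t)$, $z_0W=z''$ and $z_0T=\sin t$. Since $\lambda=0$ where $z''=0$, every achronal hypersurface with boundary $\Lambda$ lies in
\[
\mathcal N=\{|t|\leq\arccos|z'|\}.
\]
On $\mathcal N$ the vector $Y$ is in the closed future cone. We set $\sigma=\sqrt{-\pr{Y,Y}}$, so that $\sigma^2+T^2=1+|W|^2$. For $\rho\in[0,\rho_1]$ define
\[
\varphi=A\rho^\alpha,\qquad \gamma=\varphi',\qquad\beta=\rho\varphi'-\varphi=(\alpha-1)A\rho^\alpha,\qquad\text{where }A=c\rho_1^{1-\alpha}/\alpha .
\]
Then $\gamma(\rho_1)=c$ and $\beta(\rho_1)=\frac{\alpha-1}{\alpha}c\rho_1<1/4$.

\emph{Step 1: The model hypersurface.} Let $\Pi$ be given by $T=-\sigma\varphi(|W|/\sigma)$ with $0<|W|/\sigma<\rho_1$. It is parameterized by
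\[
x=\sigma\,(\zeta,\rho\omega,-\varphi),\qquad\zeta\in\Hyp^j,\quad\omega\in\mathbb S^{m-1},\quad\sigma^{-2}=1+\varphi^2-\rho^2 .
\]
Its past unit normal is $g^{-1/2}(\beta\zeta,\gamma\omega,-1)$, where $g=1+\beta^2-\gamma^2>0$. The principal curvatures are
\[
\frac{\beta}{\sigma\sqrt g}\quad(j\text{ times}),\qquad\frac{\gamma}{\rho\,\sigma\sqrt g}\quad(m-1\text{ times}),\qquad\frac{\varphi''}{(\sigma\sqrt g)^3}.
\]
The first two are obtained by differentiating the normal in $\zeta$ and $\omega$, and the third by \eqref{eq:MA} in dimension one. In their product, $\rho$ appears with exponent $j\alpha+m(\alpha-2)=0$. Since $\sigma^2g\leq2$,
\[
\det B=(\alpha-1)^{j+1}\alpha^mA^n(\sigma^2g)^{-(n+2)/2}\geq(\kappa\,c\,\rho_1^{1-\alpha})^n
\]
for a suitable $\kappa(n,j)>0$. By \eqref{eq:cond}, $\det B\geq\tan^n\theta$ on $\Pi$.

\emph{Step 2: A family of planes.} For $\zeta=(\zeta',\zeta_0)\in\Hyp^j$, $\omega\in\mathbb S^{m-1}$ and $\rho\in[0,\rho_1]$, consider the linear form
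\[
L=T+\gamma\,\omega\cdot W+\beta\pr{Y,\zeta}.
\]
We can write $z_0L=R\,(\sin(t-t_0)+b\cdot z)$ with $R>0$, $t_0=\arctan(\beta\zeta_0)\in[0,\pi/2)$ and $|b|<1$. To $L$ we associate the spacelike plane $h=t_0-\arcsin(b\cdot z)$. For fixed $z$, only one of the intervals of $t$ on which $z_0L\leq0$ meets $[-\pi/2,\pi/2]$, and its upper endpoint is $h(z)$. This has two consequences.

First, $h$ is above $\Lambda$, because $z_0L\leq\sin t+c|z''|\leq0$ on $\Lambda$. Second, at the points of $\mathcal N$ over $\D$, the sign of $L$ is that of $t-h(z)$. Indeed, at the lowest point $t=-\arccos|z'|$ we have $T<-|W|$, and so $L<0$. Therefore such a point of $\mathcal N$ is below all the planes $h$ if and only if $\Psi\leq0$, where
\[
\Psi=\sup L=T+\max_{0\leq\rho\leq\rho_1}\big(\gamma|W|-\beta\sigma\big).
\]
Where $|W|<\rho_1\sigma$ we have $\Psi=T+\sigma\varphi(|W|/\sigma)$. Elsewhere the maximum is attained at $\rho_1$.

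\emph{Step 3: The planes with $\rho=\rho_1$ are above $S_\theta(\Lambda)$.} For every $\omega$, the graph of
\[
\arcsin\big(\sqrt{1-c^2}\,z_0\sin\theta-c\,\omega\cdot z''\big)
\]
is umbilical with $B=\tan\theta\,\mathrm{Id}$, and its boundary is above $\Lambda$. By Theorem \ref{thm:comp}, $T+c|W|\leq\sqrt{1-c^2}\sin\theta$ on $S_\theta(\Lambda)$. At a point where $T+c|W|>0$, either $0\leq T\leq\sin\theta$ or $|T|\leq|W|$, and thus $\sigma\geq\cos\theta$. By \eqref{eq:cond}, it follows that $T+c|W|\leq\beta(\rho_1)\sigma$ on all of $S_\theta(\Lambda)$. This proves the claim.

\emph{Step 4: $\tilde f=\min(f_\theta,\inf h)$ is a $\theta$-supersolution.} By Step 2, $\tilde f$ extends $\lambda$. Let $\Sigma$ touch its graph from the past at $p$. If $p\in S_\theta(\Lambda)$, there is nothing to prove. Otherwise $p$ is strictly below $S_\theta(\Lambda)$, and $\Psi>0$ just above $p$, so that $\Psi(p)=0$.

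If $\sigma(p)=0$, we would have $|T|=c|W|$ and $T^2=1+|W|^2$, which is impossible. So $p$ is interior to $\mathcal N$, and $\Psi\leq0$ on $\Sigma$ near $p$. If $|W|\geq\rho_1\sigma$ at $p$, then $p$ lies on one of the planes of Step 3, which is also impossible. If $0<|W|<\rho_1\sigma$ at $p$, then $\Sigma$ touches $\Pi$ from the past, and Step 1 gives the required inequalities. Finally, if $W(p)=0$, then $T(p)=0$ and $T\leq-A\sigma^{1-\alpha}|W|^\alpha$ on $\Sigma$ near $p$. Then $\Sigma$ is tangent to $\{T=0\}$ and, since $\alpha<2$, it cannot be $C^2$.

\emph{Step 5: Conclusion.} By Theorem \ref{thm:comp}, $f_\theta\leq\tilde f$. Hence $\Psi\leq0$ on $S_\theta(\Lambda)$, which gives $f_\theta\leq0$, and $f_\theta<0$ where $z''\neq0$. Where $z''=0$ we have $f_\theta\geq f_0\geq0$ by \eqref{eq:convex}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sing}]
Given $\theta$, choose $\rho_1$ so small that $\kappa\rho_1^{1-\alpha}\geq2\tan\theta$. Then \eqref{eq:cond} holds for $c<1$ close to $1$. The function $\lambda=-\arcsin(c|z''|)$ is $c$-Lipschitz on $\partial\D$. By Proposition \ref{prop:barrier}, $\{t=0,\,z''=0\}\cong\Hyp^j$ is a face of $S_\theta(\Lambda)$. It is not contained in $\partial_+\Dd(\Lambda)$, because $f_{\pi/2}(0)=\arccos c>0$. A $C^2$ solution of \eqref{eq:main} with boundary $\Lambda$ would coincide with $S_\theta(\Lambda)$, by Theorem \ref{thm:unique}, but it contains no geodesic segment.
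\end{proof}

\subsection{A compact example}

The example is a folded hypersurface in the spirit of Monclair, Schlenker and Tholozan \cite{MST}. We build it from a reflection group, as Lee and Marquis do in higher dimension \cite{LM}.

\begin{proof}[Proof of Theorem \ref{thm:compact}]
\emph{Step 1: A reflection group.} Let $Q$ be a compact right-angled dodecahedron in the plane $\Hyp^3=\{t=0\}$ of $\AdS^4$, and let $e$ be the future unit normal of this plane. Let $n_1,\dots,n_{12}\in e^\perp$ be the outward unit normals of the faces of $Q$, numbered so that the first two faces share an edge. Put
\[
\nu_i=\sqrt{3/2}\;n_i-\sqrt{1/2}\;e\quad(i=1,2),\qquad\nu_i=n_i\quad(i\geq3).
\]
These are unit spacelike vectors, and $\pr{\nu_1,\nu_2}=-1/2$. The other products of distinct vectors are $0$ for adjacent faces and at most $-1$ for non-adjacent faces. The reflection $s_i$ in $\nu_i^\perp$ lifts to an isometry of $\AdS^4$ fixing the $i$-th face. This defines an action of the Coxeter group $G$ in which $s_1s_2$ has order $3$, the other pairs of adjacent faces give commuting generators, and there are no further relations.

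\emph{Step 2: An invariant hypersurface.} Let $X$ be obtained from $G\times Q$ by gluing $(w,x)$ to $(ws_i,x)$ for $x$ in the $i$-th face. The faces through a point $x\in Q$ generate a finite subgroup $G_x$. So $X$ is a complete piecewise hyperbolic space on which $G$ acts properly and cocompactly. Consider the map $X\to\AdS^4$ sending $(w,x)$ to $wx$.

The vectors $\nu_i$ of the faces through $x$ span a spacelike subspace of $T_x\AdS^4$. Choose a timelike vector orthogonal to it. The projection along this vector commutes with $G_x$, and maps the tangent cone of $Q$ bijectively onto a chamber of $G_x$. Hence $X$ is locally embedded as a piecewise spacelike graph. Its projection to $\D$, with the hyperbolic metric $z_0^{-2}g_{\mathbb S}$, is then a local homeomorphism which does not decrease lengths. By completeness it is a covering, and so a homeomorphism.

We have obtained a $G$-invariant achronal hypersurface $X$ which contains no light ray. Let $\Lambda$ be its boundary. Then $X$ is a Cauchy hypersurface of $\Dd(\Lambda)$. For a torsion-free subgroup $\Gamma<G$ of finite index, $\Dd(\Lambda)/\Gamma$ is a maximal globally hyperbolic spacetime with closed Cauchy hypersurface $X/\Gamma$ (see \cite{ABBZ,MST}).

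\emph{Step 3: $\Lambda$ satisfies the hypothesis of Proposition \ref{prop:barrier}.} Let $x\in Q$, and let $w=s_{i_1}\cdots s_{i_r}$ be a reduced word. Then
\[
wx-x=-2\sum_{l=1}^r\pr{x,\nu_{i_l}}\,s_{i_1}\cdots s_{i_{l-1}}\nu_{i_l}.
\]
Here $\pr{x,\nu_{i_l}}\leq0$, and each root $s_{i_1}\cdots s_{i_{l-1}}\nu_{i_l}$ is a nonnegative combination of the $\nu_i$ \cite[Section 4.2]{BB}. Since $\pr{\nu_i,e}\geq0$ for all $i$, we get $\pr{\cdot,e}\geq0$ on $X$.

The edge common to the first two faces is orthogonal to the faces at its ends. Reflecting in these shows that $X$ contains the whole geodesic $\ell$ which extends the edge. Choose new coordinates $(Y,W,T)\in\R^{1,1}\times\R^2\times\R$, with $o\in\ell$, in which $\R^{1,1}$ is spanned by $\ell$ and $\R^2$ by $\nu_1,\nu_2$. The timelike vector $e$ is orthogonal to $\ell$ but not to $\nu_1$. So the inequality $\pr{\cdot,e}\geq0$ takes the form $T+c_1\,\omega\cdot W\leq0$, with $|\omega|=1$ and $0<c_1<1$.

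The element $s_1s_2$ preserves $X$ and $T$, and rotates $W$ by the angle $2\pi/3$. Hence $T+\frac{c_1}{2}|W|\leq0$ on $X$. Since $o\in X$, we have $|t|\leq\pi/2$ on $X$. Therefore $\lambda\leq-\arcsin(c|z''|)$ with $c=c_1/2$, and equality holds at the endpoints of $\ell$.

\emph{Step 4: Conclusion.} Take $j=1$ and $\rho_1=1/2$. Condition \eqref{eq:cond} holds for all small $\theta$, and then $S_\theta(\Lambda)$ contains $\ell$. A spacelike $C^2$ Cauchy hypersurface of $\Dd(\Lambda)/\Gamma$ satisfying \eqref{eq:main} would lift to a $\theta$-hypersurface with boundary $\Lambda$ containing no geodesic. This contradicts Theorem \ref{thm:unique}.
\end{proof}

\end{document}
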